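\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\newtheorem{main-theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{A support theorem for the fixed energy Calder\'on problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

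\begin{document}

\begin{abstract}
For radial potentials, the Born approximation shows that the linearized Calder\'on problem detects exactly the outer layer in which two potentials agree. We prove a local uniqueness theorem of this kind without symmetry, sign or smoothness assumptions, in every dimension $d\ge2$ and at any fixed energy. Two bounded potentials coincide outside a compact set $E$ with connected complement if and only if the difference of their Dirichlet-to-Neumann maps is bounded by the $L^2(E)$ norms of the solutions for one of them. As a consequence, the linearized monotonicity test recovers the outer support of every bounded real perturbation, and the radius of the support of a potential is the exponential decay rate of its data in spherical harmonics. The proof rests on $L^2$ estimates for a pair of Schr\"odinger equations in thin neighborhoods of the diagonal of $\R^d\times\R^d$.
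\end{abstract}

\maketitle

\section{Introduction}

\subsection{Outline of the article}
Let $\Omega\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain and fix an energy $\ka\in\C$. Write $X_\ka$ for the set of $q\in L^\infty(\Omega,\C)$ such that $\ka$ is not a Dirichlet eigenvalue of $-\Delta+q$. For $q\in X_\ka$ and $f\in H^{1/2}(\partial\Omega)$, let $u_q^f$ be the solution of
\[
(-\Delta+q-\ka)u=0\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=f .
\]
The Dirichlet-to-Neumann (DtN) map is $\Lambda_{q,\ka}f=\partial_\nu u^f_q$. The Gel'fand-Calder\'on problem concerns the inversion of $\Phi^\ka:q\mapsto\Lambda_{q,\ka}$. In terms of the bilinear pairing on $\partial\Omega$, the differential of this map is
\[
\langle \dd\Phi^\ka_q(h)f,g\rangle=\int_\Omega h\,u_q^f u_q^g\,\dd x .
\]
The map $\Phi^\ka$ is injective by \cite{SU87,Nac88,Nov88} for $d\ge3$ and by \cite{Buk08,BIY15} for $d=2$; see also \cite{Fei26}. We study two finer questions.
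\begin{enumerate}[i)]
\item \textbf{Local uniqueness.} Which features of the DtN map determine the potential in an outer part of $\Omega$, regardless of what lies further inside?
\item \textbf{Validity of linearization.} Which properties of a large perturbation $q-q_0$ can be read exactly from $\Lambda_{q,\ka}-\Lambda_{q_0,\ka}$ using only the linear map $\dd\Phi^\ka_{q_0}$?
\end{enumerate}

For radial potentials in the ball, both are answered by Maci\`a, Mero\~no and S\'anchez-Mendoza \cite{MMS25}, after \cite{DMMN24} for $\ka=0$. They solve $\dd\Phi_0^\ka(q^{\rm B}_\ka)=\Lambda_{q,\ka}-\Lambda_{0,\ka}$, and prove that two potentials agree in $\{b<|x|<1\}$ exactly when their Born approximations $q^{\rm B}_\ka$ do. This is a form of Simon's local Borg-Marchenko theorem \cite{Sim99}; see \cite{DN16} for phase shifts and \cite{CMMS26} for conductivities. These arguments depend on separation of variables.

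Without symmetry, the exact results that we know of restrict the perturbation. Harrach and Seo \cite{HS10} proved that linearization preserves the outer support for piecewise analytic conductivities. The monotonicity, factorization and enclosure methods \cite{HU13,HPS19,KG08,Ike00} need the perturbation to have a sign near the boundary of its support, at least locally, or to be piecewise analytic. Analytic continuation of scattered fields \cite{KS03} needs no such hypothesis, but in general gives only a lower bound for the convex hull of the support. On the related problem of local boundary data, the linearized case is treated in \cite{DKSU09} and, for analytic backgrounds, in \cite{BLU26}. Uniqueness for smooth metrics from one boundary patch is announced in \cite{OAI26}.

This article removes the restrictions on the perturbation. Its main results are the following.
\begin{enumerate}[i)]
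\item \textbf{Local uniqueness for all bounded potentials.} Theorem \ref{thm:local} characterizes the equality of two potentials outside a compact set.
\item \textbf{Linearization recovers the outer support.} This is Theorem \ref{thm:linear}, which also covers $W^{2,\infty}$ conductivities.
\item \textbf{A formula for the radius of the support.} See Theorem \ref{thm:radius}.
\item \textbf{A support theorem for products of solutions.} Theorem \ref{thm:products} implies the other three.
\end{enumerate}

\subsection{Statement of the main results}
Functions on $\Omega$ are extended by zero. If $S\subset\R^d$ is compact, $\widehat S$ is the complement of the unbounded component of $\R^d\setminus S$. We call $\widehat{\supp h}$ the \emph{outer support} of $h$. Throughout, $E$ denotes a compact set with $\widehat E=E$.

\begin{main-theorem}\label{thm:local}
Let $q_1,q_2\in X_\ka$. Then $q_1=q_2$ a.e.\ in $\Omega\setminus E$ if and only if there is $\alpha>0$ such that
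\begin{equation}\label{eq:test}
|\langle(\Lambda_{q_2,\ka}-\Lambda_{q_1,\ka})f,g\rangle|\le\alpha\,\|u_{q_1}^f\|_{L^2(E)}\|u_{q_1}^g\|_{L^2(E)}
\qquad\text{for all } f,g\in H^{1/2}(\partial\Omega).
\end{equation}
\end{main-theorem}

The right-hand side of \eqref{eq:test} involves only $q_1$. The case $E=\emptyset$ is the global uniqueness theorem, which is not used in the proof.

\begin{main-theorem}\label{thm:linear}
Let $q_0,q\in X_\ka$.
\begin{enumerate}[i)]
\item If $\ka,q_0,q$ are real, then $\supp(q-q_0)\subset E$ if and only if, for some $\alpha>0$ and in the sense of quadratic forms,
\[
-\alpha\,\dd\Phi^\ka_{q_0}(1_E)\le\Lambda_{q,\ka}-\Lambda_{q_0,\ka}\le\alpha\,\dd\Phi^\ka_{q_0}(1_E).
\]
\item If $h\in L^\infty(\Omega)$ solves $\dd\Phi^\ka_{q_0}(h)=\Lambda_{q,\ka}-\Lambda_{q_0,\ka}$, then $h$ and $q-q_0$ have the same outer support.
\item Let $\gamma_0,\gamma\in W^{2,\infty}(\Omega)$ be uniformly positive conductivities that agree near $\partial\Omega$, with DtN maps $\Lambda_{\gamma_0},\Lambda_\gamma$, and let $E\subset\Omega$. Then $\gamma=\gamma_0$ in $\Omega\setminus E$ if and only if, for some $\alpha>0$ and all real solutions $u\in H^1(\Omega)$ of $\dv(\gamma_0\nabla u)=0$,
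\[
|\langle(\Lambda_\gamma-\Lambda_{\gamma_0})u,u\rangle|\le\alpha\int_E|\nabla u|^2\,\dd x .
\]
\end{enumerate}
\end{main-theorem}

In the unit ball, let $\cP_\ell$ be the orthogonal projection of $L^2(\mathbb S^{d-1})$ onto the spherical harmonics of degree $\ell$.

\begin{main-theorem}\label{thm:radius}
Let $\Omega$ be the unit ball and let $0,q\in X_\ka$, with $q\neq0$ not necessarily radial. Then
\[
\limsup_{\ell+m\to\infty}\big\|\cP_\ell(\Lambda_{q,\ka}-\Lambda_{0,\ka})\cP_m\big\|^{1/(\ell+m)}=\max\{|x|:x\in\supp q\}.
\]
\end{main-theorem}

In the last result the function $w$ is unrelated to the potentials.

\begin{main-theorem}\label{thm:products}
Let $q_1,q_2,w\in L^\infty(\R^d,\C)$ have compact support, and let $B$ be an open ball containing $S:=E\cup\supp w$. Suppose that
\begin{equation}\label{eq:products}
\Big|\int w\,u_1u_2\,\dd x\Big|\le\alpha\,\|u_1\|_{L^2(E)}\|u_2\|_{L^2(S)}
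\end{equation}
whenever $u_j\in L^2(B)$ and $(-\Delta+q_j)u_j=0$ in $B$. Then $\supp w\subset E$.
\end{main-theorem}

\begin{remark}
These theorems extend the local uniqueness part of \cite{MMS25}, with the linearization taken at one of the two potentials. We do not claim that a Born approximation exists for non-radial potentials, and we prove no stability estimate. Theorem \ref{thm:local} and Theorem \ref{thm:linear} i) do not need its existence.
\end{remark}

Complex geometrical optics solutions do not seem sufficient for Theorem \ref{thm:products}, because the product of their norms in \eqref{eq:products} is exponentially large. We use instead functions $H(x,y)$ that solve the first equation in $x$ and the second in $y$, in a tube $|y-x|<r(x)$. If $\log r$ is strictly concave and $r$ varies slowly, this system can be solved with bounds that stay uniform as the tube collapses to the diagonal away from $E$. The values $H(x,x)$ can then be prescribed approximately while $H$ stays small near $E$.

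The scheme follows H\"ormander's $L^2$ method and its use for Runge approximation \cite{Hor65}. The key identity is of the type introduced by Guillemin and Kazhdan \cite{GK80} and used for conformal Killing tensors and ray transforms in \cite{DS11,PS23}. The localization by a Kelvin transform comes from \cite{DKSU09}. We know \cite{OAI26} only through its abstract. Nothing from it is used, but an overlap of methods cannot be excluded.

Theorems \ref{thm:local} to \ref{thm:products} are proved in Section \ref{sec:proofs}. The main auxiliary result, Theorem \ref{thm:solve}, is proved in Section \ref{sec:solve}.

\section{Carleman estimates and Runge approximation}

Let $B_R$ be the open ball of radius $R$ centered at $0$, and let $P=-\Delta+q$ with $q\in L^\infty(\R^d,\C)$. Solutions of $Pu=0$ in $L^2_{\rm loc}$ belong to $W^{2,p}_{\rm loc}$ for all $p<\infty$, and they have the unique continuation property. We use two classical inequalities. If $B$ is a ball and $|\theta|=1$, then
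\begin{equation}\label{eq:lincarl}
\tau\|e^{\tau\theta\cdot x}v\|_{L^2}\le C\|e^{\tau\theta\cdot x}\Delta v\|_{L^2},\qquad v\in H^2_0(B),\ \tau\geq1 .
\end{equation}
Next, suppose that on a compact set the smooth function $\phi$ has no critical points, and that its Hessian has positive trace on every $2$-plane. Then, for $v\in H^2$ supported in this set and $\tau$ large \cite[Theorem 8.3.1]{Hor63},
\begin{equation}\label{eq:horm}
\tau^3\|e^{\tau\phi}v\|_{L^2}^2+\tau\|e^{\tau\phi}\nabla v\|_{L^2}^2\le C\|e^{\tau\phi}\Delta v\|_{L^2}^2 .
\end{equation}

\begin{lemma}\label{lem:basic}
Let $B$ be an open ball.
\begin{enumerate}[i)]
\item If $\nu\in L^2(B)$ and $\int\nu u=0$ for all solutions $u\in L^2(B)$, then $\nu=Pv$ for a unique $v\in H^2_0(B)$. Moreover $\|v\|_{H^2}\le C\|\nu\|_{L^2}$ and $\supp v\subset\widehat{\supp\nu}$.
\item If $S=\widehat S\subset B$, every solution near $S$ is a limit in $L^2(S)$ of solutions in $L^2(B)$.
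\item For $\tau$ large and $g\in L^2(B)$, there is a solution of $Pt=g$ in $B$ with $\|e^{-\tau\theta\cdot x}t\|_{L^2}\le C\|e^{-\tau\theta\cdot x}g\|_{L^2}$, where $C$ is independent of $\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
For large $\tau$, \eqref{eq:lincarl} holds with $P$ in place of $\Delta$. This gives iii) by duality. It also shows that $P$ is injective on $H_0^2(B)$ with closed range, which together with unique continuation gives i). If $\nu\in L^2(S)$ annihilates the solutions in $B$, then $\nu=Pv$ with $\supp v\subset S$, so $\nu$ annihilates the solutions near $S$. This proves ii).
\end{proof}

\begin{lemma}\label{lem:kink}
Let $\theta,\theta'$ be orthogonal unit vectors, let $\eta,\eps>0$, and set
\[
\phi(x)=\tfrac\eta2\log(|x|^2+\eps^2)-\theta\cdot x+\eta|\theta'\cdot x| .
\]
Then $\|e^{\tau\phi}v\|_{L^2}\le C\|e^{\tau\phi}Pv\|_{L^2}$ for all $v\in H^2_0(B_2)$ and all large $\tau$.
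\end{lemma}
\begin{proof}
We have $\phi=\max(\phi_+,\phi_-)$, where $\phi_\pm$ has $\pm\theta'\cdot x$ in place of $|\theta'\cdot x|$. The trace of $\phi_\pm''$ on any $2$-plane is at least $2\eta\eps^2(|x|^2+\eps^2)^{-2}$. A critical point of $\phi_\pm$ is a positive multiple of $\theta\mp\eta\theta'$. Hence, for some $\delta>0$, there is none in $\overline B_2\cap\{\pm\theta'\cdot x\ge-\delta\}$. Apply \eqref{eq:horm} with the weight $\phi_\pm$ to $\chi_\pm v$, where $\chi_\pm$ equals $1$ near $\{\pm\theta'\cdot x\ge0\}$ and is supported in $\{\pm\theta'\cdot x\ge-\delta\}$. Add the two inequalities. Since $\phi_\pm\le\phi$, with equality on $\{\pm\theta'\cdot x\ge0\}$, the commutators and the potential are absorbed for large $\tau$.
\end{proof}

\section{Bi-solutions in tubes}

In this section $P_j=-\Delta+q_j$ with $q_j\in L^\infty(\R^d,\C)$. On functions of $(x,y)$, $P_1$ acts in $x$ and $P_2$ acts in $y$. A \emph{bi-solution} is a function $H\in L^2_{\rm loc}$ with $P_1H=P_2H=0$. Since $P_1+P_2$ is elliptic, bi-solutions are $C^1$ and satisfy the usual interior estimates. For a positive function $r$ we write
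\[
\cT(r)=\{(x,y):|x|\le\tfrac32,\ |y-x|\le r(x)\}.
\]
We assume that $w\in L^\infty$ is supported in $\overline B_1$, and that
\begin{equation}\label{eq:hyp}
\Big|\int w\,u_1u_2\,\dd x\Big|\le\alpha\|u_1\|_{L^2(B_\eps)}\|u_2\|_{L^2(B_1)}\qquad\text{whenever }P_ju_j=0\text{ in }B_2 .
\end{equation}
Our goal is the following result. It is essential that $\eps$ does not depend on the potentials.

\begin{proposition}\label{prop:model}
There is $\eps>0$, depending only on $d$, such that \eqref{eq:hyp} implies $w=0$ a.e.\ in $\{|x|>1/2\}$.
\end{proposition}

\subsection{Tubes of constant radius}
Fix a smooth $\chi$ with $\chi=0$ for $|x|\le1/8$ and $\chi=1$ for $|x|\ge1/5$.

\begin{proposition}\label{prop:thin}
Let $0<r_0<1/10$ and $\cN=\{|x|\le1/4,\ |y-x|\le r_0\}$. There is $\eps>0$, depending only on $d$ and $r_0$, such that \eqref{eq:hyp} implies the following. For some constant $A$ and all bi-solutions $H$ defined near $\cT(r_0)$,
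\begin{equation}\label{eq:star}
\Big|\int\chi(x)w(x)H(x,x)\,\dd x\Big|\le A\|H\|_{L^2(\cN)} .
\end{equation}
\end{proposition}
\begin{proof}
Put $r'=r_0/3$, $\eta=r'/(10\sqrt d)$ and $\eps=\frac12e^{-2/\eta}$. Let $u$ solve $P_2u=0$ in $B_2$. By \eqref{eq:hyp} and the Riesz theorem there is $\beta u\in L^2(B_\eps)$, linear in $u$, such that $\|\beta u\|_{L^2}\le\alpha\|u\|_{L^2(B_1)}$ and $wu-\beta u$ annihilates the solutions of $P_1$ in $B_2$. Lemma \ref{lem:basic} gives a linear map $V$ with
\begin{equation}\label{eq:V}
P_1Vu=wu-\beta u,\qquad \supp Vu\subset\overline B_1 .
\end{equation}
Fix $x_1$ with $1/10\le|x_1|\le5/4$, and let $B'=B(x_1,\eta)$ and $B''=B(x_1,r')$. We first show that $Vu$ on $B'$ is controlled by $u$ on $B''$.

\emph{Step 1: exponential bounds.} The weight of Lemma \ref{lem:kink} satisfies $\phi\le-\theta\cdot x+2\eta$ on $B_1$, $\phi\le-1$ on $B_\eps$, and $\phi\ge-\theta\cdot x_1-4\eta$ on $B'$. Also $\|u\|_{L^2(B_1)}\le e^\tau\|e^{-\tau\theta\cdot y}u\|_{L^2(B_2)}$. Applying that lemma to \eqref{eq:V}, we get for $\tau\ge\tau_0$
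\begin{equation}\label{eq:exp}
\|Vu\|_{L^2(B')}\le Ce^{\tau(\theta\cdot x_1+6\eta)}\|e^{-\tau\theta\cdot y}u\|_{L^2(B_2)} .
\end{equation}

\emph{Step 2: half-spaces.} Let $\Sigma_\theta=\{y\in\overline B_3:\theta\cdot(y-x_1)\le9\eta\}$ and $c=\theta\cdot x_1+7\eta$. Let $u\in L^2(B_4)$ be a solution of $P_2$. Take a cutoff $\vartheta(y)$ equal to $1$ for $\theta\cdot y\le c$ and to $0$ for $\theta\cdot y\ge c+\eta$. Then $g=P_2(\vartheta u)$ is supported in $\{\theta\cdot y\ge c\}$, and $\|g\|_{L^2(B_2)}\le C\|u\|_{L^2(\Sigma_\theta)}$. Let $t_\tau$ be the solution of $P_2t_\tau=g$ in $B_2$ given by Lemma \ref{lem:basic} iii). The solutions $u_\tau=\vartheta u-t_\tau$ satisfy, in $L^2(B_2)$,
\[
\|e^{-\tau\theta\cdot y}(u_{\tau+1}-u_\tau)\|\le Ce^{-\tau c}\|u\|_{L^2(\Sigma_\theta)},\qquad
\|e^{-\tau\theta\cdot y}(u-u_\tau)\|\le Ce^{-\tau c}\|u\|_{L^2(B_4)} .
\]
By \eqref{eq:exp}, $Vu_\tau\to Vu$ in $L^2(B')$, and the increments $V(u_{\tau+1}-u_\tau)$ have norm at most $Ce^{-\eta\tau}\|u\|_{L^2(\Sigma_\theta)}$. The same bound holds for $Vu_{\tau_0}$. Summing, we obtain
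\[
\|Vu\|_{L^2(B')}\le C\|u\|_{L^2(\Sigma_\theta)} .
\]

\emph{Step 3: balls.} Let $\theta$ range over the $2d$ signed coordinate vectors, and fix one of them, $\theta_1$. The intersection of the sets $\Sigma_\theta$ is a cube $Q\subset B''$. Take $\zeta\in L^2(B')$ of norm one. By Step 2, the functional $u\mapsto\int\zeta\,Vu$ is represented by functions $\nu_\theta\in L^2(\Sigma_\theta)$ of norm at most $C$. By Lemma \ref{lem:basic} i), $\nu_\theta-\nu_{\theta_1}=P_2\varphi_\theta$ with $\varphi_\theta$ bounded in $H_0^2(B_4)$.

For two directions $\theta,\tilde\theta$, the set $\Sigma_\theta\cup\Sigma_{\tilde\theta}$ is star-shaped, so its complement is connected. Therefore $\varphi_\theta=\varphi_{\tilde\theta}$ on that complement. The functions $\varphi_\theta|_{\R^d\setminus\Sigma_\theta}$ thus define a single function $\varphi$ outside $Q$, and $\nu_{\theta_1}+P_2\varphi=0$ there. Let $\vartheta'$ vanish near $Q$ and equal $1$ outside $B''$. Then $\nu_{\theta_1}+P_2(\vartheta'\varphi)$ represents the same functional, is supported in $\overline{B''}$, and has norm at most $C$. So $\|Vu\|_{L^2(B')}\le C\|u\|_{L^2(B'')}$. Since $P_1Vu=wu$ in $B'$, interior estimates give
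\begin{equation}\label{eq:locV}
\|Vu\|_{C^1(B(x_1,\eta/2))}\le C\|u\|_{L^2(B'')} .
\end{equation}

\emph{Step 4: a current.} Suppose first that $H$ is a finite sum of products $u_1(x)u_2(y)$, where $u_1$ solves $P_1u_1=0$ in $B(x_1,2\eta)$ and $u_2\in L^2(B_4)$ solves $P_2u_2=0$. Define
\[
J(x)=\big(\nabla V[H(x,\cdot)]\big)(x)-\big(V[\nabla_xH(x,\cdot)]\big)(x).
\]
For a single product this is $u_1\nabla Vu_2-Vu_2\nabla u_1$. By \eqref{eq:V}, \eqref{eq:locV} and interior estimates in $x$, on $B(x_1,\eta/2)$ we have
\begin{equation}\label{eq:J}
\dv J=-w(x)H(x,x),\qquad |J|\le C\|H\|_{L^2(B'\times B'')},\qquad J=0\text{ for }|x|>1 .
\end{equation}

A bi-solution near $\cT(r_0)$ is a limit of such sums in $L^2(B(x_1,2\eta)\times B(x_1,2r'))$. To see this, expand it in an orthonormal basis of solutions of $P_2$ in a slightly larger ball, and use Lemma \ref{lem:basic} ii). So $J$ is defined by continuity and satisfies \eqref{eq:J}. If $|x_1-x_2|<\eta$, one approximating sequence serves for both centers, so the local definitions agree. Finally $\int\chi wH(x,x)\,\dd x=\int\nabla\chi\cdot J\,\dd x$. Covering $\supp\nabla\chi$ by finitely many balls gives \eqref{eq:star}.
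\end{proof}

\subsection{Collapsing tubes}
For $M\ge1$, define $g=g_M(t)$ for $t\ge0$ by
\[
t=g/M+2(1-e^{-g/2}).
\]
With a constant $\eps_0\in(0,1)$ to be chosen, set
\[
r=r_M(x)=\tfrac14\eps_0e^{-g(8|x|^2)},\qquad\psi=-\log r,\qquad\mu=2g'(8|x|^2).
\]
We have $g'=(M^{-1}+e^{-g/2})^{-1}\in[\frac12,e^{g/2}]$. The function $s=g'e^{-g/2}$ lies in $(0,1)$, and $g''=\frac12sg'^2$, $s'=\frac12s(s-1)g'$. Hence $g''\ge0$ and $|g^{(k)}|\le C_kg'^k$. It follows that on $B_2$, with $C$ depending only on $d$,
\begin{equation}\label{eq:adm}
\mu\ge1,\quad r\mu^2\le\eps_0,\quad\psi''\ge\mu I,\quad|\nabla\mu|\le C\mu^2,\quad|\partial^a\psi|\le C\mu^{|a|}\ \ (1\le|a|\le4).
\end{equation}
Directly from the definition of $g$, we also have
\begin{equation}\label{eq:shape}
r_1\ge\tfrac14\eps_0e^{-32}\text{ on }B_2,\qquad r_M\ge\tfrac18\eps_0\text{ on }\overline B_{1/4},\qquad r_M\le e^{-M(8|x|^2-2)} .
\end{equation}
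So the tube collapses over $\{|x|>1/2\}$ as $M\to\infty$, but not over $B_{1/4}$.

Given $Y=B_R$ with $R\le2$, let $\cU=\{x\in Y,\ |y-x|<r(x)\}$ and
\[
\|u\|_K^2=\int_Y\int_{B_1}|u(x,x+r(x)\xi)|^2(1-|\xi|^2)^K\,\dd\xi\,\dd x .
\]

\begin{theorem}\label{thm:solve}
There are $\eps_0$ and $C$, depending only on $d$, and $K_0$, depending only on $d$ and $\|q_j\|_{L^\infty}$, such that the following holds for all $M\ge1$ and $K\ge K_0$. If $F=(F_1,F_2)$ satisfies $\|rF\|_K<\infty$ and $P_2F_1=P_1F_2$ in $\cU$, then there is $u$ with
\[
P_1u=F_1,\quad P_2u=F_2\ \text{ in }\cU,\qquad\|u\|_K\le C\|rF\|_K .
\]
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:model}]
Take $\eps_0$ from Theorem \ref{thm:solve}, put $r_0=\eps_0e^{-32}/16$, and take $\eps$ from Proposition \ref{prop:thin}. We claim that for every $M\ge1$, \eqref{eq:star} holds with the same constant $A$ for all bi-solutions near $\cT(r_M/4)$. For $M=1$ this follows from $r_0\le r_1/4$. Since $\log r_M$ depends continuously on $M$, uniformly on $B_2$, it suffices to pass from $M'$ to $M$ when $r_{M'}\le2r_M$.

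Let $H$ be a bi-solution near $\cT(r/4)$, where $r=r_M$, and write $\sigma=|y-x|/r(x)$. Choose $R>3/2$ so that $H$ is defined near $\{|x|\le R,\ \sigma\le1/4\}$. Let $\vartheta(\sigma)$ equal $1$ for $\sigma\le1/5$ and $0$ for $\sigma\ge1/4$. The bounded functions $F_j=P_j(\vartheta H)$ vanish for $\sigma<1/5$, so $\|rF\|^2_K\le C(24/25)^K$. The solutions $u_K$ given by Theorem \ref{thm:solve} therefore satisfy
\[
\|u_K\|^2_{L^2(\{\sigma<1/6\})}\le C(36/35)^K(24/25)^K\longrightarrow0\qquad(K\to\infty).
\]
The functions $\vartheta H-u_K$ are bi-solutions in $\cU$, which is a neighborhood of $\cT(r_{M'}/4)$. So they satisfy \eqref{eq:star}. They converge to $H$ locally uniformly in $\cU\cap\{\sigma<1/6\}$. By \eqref{eq:shape} this set contains $\cN$, and it contains the diagonal over $\overline B_1$. The claim follows.

Now fix $K=K_0$ and $Y=B_2$, and let $f\in C_c^\infty(\{1/2<|x|<2\})$, regarded as a function of $(x,y)$. Theorem \ref{thm:solve} with $F_j=-P_jf$ gives a bi-solution $H=f+u$ in $\cU$ with
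\[
\|u\|_K\le C\delta_M,\qquad\delta_M:=\sup_{\supp f}r_M ,
\]
where $C$ is independent of $M$. On $\cN$ we have $H=u$, so $\|H\|_{L^2(\cN)}\le C\delta_M$. The equation $P_2u=-q_2(y)f(x)$, rescaled to the unit ball, gives
\[
|u(x,x)|\le C\|u(x,x+r(x)\,\cdot)\|_{L^2(B_{1/2})}+Cr(x)^2|f(x)| .
\]
Thus $\int_{B_1}|u(x,x)|\,\dd x\le C\delta_M$, and \eqref{eq:star} yields $|\int wf|\le C\delta_M$. By \eqref{eq:shape}, $\delta_M\to0$ as $M\to\infty$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:products}}
Suppose that $\supp w\not\subset E$. Join a distant point to a point of $\supp w$ by a path that stays at distance at least $\delta>0$ from $E$. Let $\rho=\eps\delta/2$, with $\eps$ as in Proposition \ref{prop:model}. Let $a$ be the first point of the path at distance $\rho$ from $\supp w$. Then the ball $B(a,\rho)$ is disjoint from $\widehat S$, and its boundary meets $\supp w$.

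Make the change of variables $x=a+\rho X/|X|^2$, and set
\[
U_j(X)=|X|^{2-d}u_j(x),\qquad\tilde q_j(X)=\rho^2|X|^{-4}q_j(x),\qquad\tilde w(X)=\rho^d|X|^{-4}w(x).
\]
The functions $\tilde q_j$ and $\tilde w$ are bounded, since they vanish near $X=0$. The images of $S$ and $E$ are compact subsets of $\overline B_1\setminus\{0\}$ and $B_\eps\setminus\{0\}$, respectively.

If $(-\Delta+\tilde q_j)U_j=0$ in $B_2$, then $u_j$ solves $(-\Delta+q_j)u_j=0$ near $\widehat S$. By Lemma \ref{lem:basic} ii), \eqref{eq:products} holds for these $u_j$. Since $\int wu_1u_2\,\dd x=\int\tilde wU_1U_2\,\dd X$, we obtain \eqref{eq:hyp} for $\tilde w$ and $\tilde q_j$. Proposition \ref{prop:model} gives $\tilde w=0$ for $|X|>1/2$. This is a contradiction, because $\supp\tilde w$ meets the unit sphere.\qed

\subsection{Proof of Theorem \ref{thm:local}}
Let $w=q_2-q_1$, and let $R_j$ be the inverse of $-\Delta+q_j-\ka$ in $\Omega$ with Dirichlet conditions. We have Alessandrini's identity and two resolvent identities:
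\[
\langle(\Lambda_{q_2,\ka}-\Lambda_{q_1,\ka})f,g\rangle=\int_\Omega w\,u^f_{q_2}u^g_{q_1}\,\dd x,\qquad
u^f_{q_1}-u^f_{q_2}=R_1(wu^f_{q_2})=R_2(wu^f_{q_1}).
\]
If $\supp w\subset E$, then $\|u^f_{q_2}\|_{L^2(E)}\le C\|u^f_{q_1}\|_{L^2(E)}$, and \eqref{eq:test} follows.

Conversely, assume \eqref{eq:test}. Let $u_j$ be solutions for the potentials $(q_j-\ka)1_\Omega$ in a ball containing $\overline\Omega\cup E$. Take $f=u_2|_{\partial\Omega}$ and $g=u_1|_{\partial\Omega}$. Then $\|u^f_{q_1}\|_{L^2(E)}\le C\|u_2\|_{L^2(E\cup\supp w)}$, so \eqref{eq:products} holds. Theorem \ref{thm:products} gives $\supp w\subset E$.\qed

\subsection{Proof of Theorem \ref{thm:linear}}
In part i), the two inequalities are equivalent to \eqref{eq:test} by polarization.

In part ii), \eqref{eq:test} holds with $E=\widehat{\supp h}$, so $\supp(q-q_0)\subset\widehat{\supp h}$. For the other inclusion take $E=\widehat{\supp(q-q_0)}$. By Theorem \ref{thm:local}, \eqref{eq:test} holds for this set. This is \eqref{eq:products} for $w=h$, with both potentials equal to $(q_0-\ka)1_\Omega$. Hence $\supp h\subset E$.

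In part iii), let $u_\gamma$ be the solution for $\gamma$ with the same boundary values as $u$. Then $\langle(\Lambda_\gamma-\Lambda_{\gamma_0})u,u\rangle=\int(\gamma-\gamma_0)\nabla u_\gamma\cdot\nabla u$ and $\|\nabla(u_\gamma-u)\|_{L^2}\le C\|(\gamma-\gamma_0)\nabla u\|_{L^2}$. This proves necessity.

For sufficiency, set $q=\Delta\sqrt\gamma/\sqrt\gamma$ and define $q_0$ likewise. The form of $\Lambda_\gamma-\Lambda_{\gamma_0}$ at $u$ equals that of $\Lambda_{q,0}-\Lambda_{q_0,0}$ at $\sqrt{\gamma_0}\,u$. By Caccioppoli's inequality and part i), $q=q_0$ outside $\widehat{E'}$ for every compact neighborhood $E'\subset\Omega$ of $E$. The intersection of these sets is $E$. So $\sqrt\gamma-\sqrt{\gamma_0}$ solves $(-\Delta+q_0)v=0$ in $\Omega\setminus E$ and vanishes near $\partial\Omega$. Every component of $\Omega\setminus E$ reaches $\partial\Omega$, and unique continuation concludes the proof.\qed

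\subsection{Proof of Theorem \ref{thm:radius}}
If $f$ is a spherical harmonic of degree $\ell$, then $u_0^f(x)=b_\ell(|x|)f(x/|x|)$. The power series of the Bessel functions gives $b_\ell(s)=s^\ell(1+O(1/\ell))$, uniformly on $[0,1]$. For $0<b\le1$ it follows that
\[
\|u^f_0\|^2_{L^2(B_b)}=\sum_\ell c_\ell^2\|\cP_\ell f\|_{L^2}^2,\qquad c_\ell\asymp(1+\ell)^{-1/2}b^\ell ,
\]
for arbitrary $f$. Let $m_{\ell m}$ be the norms in the statement and $L$ the upper limit. If $\supp q\subset\overline B_b$, then \eqref{eq:test} gives $m_{\ell m}\le\alpha c_\ell c_m$, so $L\le b$. If $L<b$, then $\sum m_{\ell m}^2(c_\ell c_m)^{-2}<\infty$. By the Cauchy-Schwarz inequality, \eqref{eq:test} holds with $E=\overline B_b$, and therefore $\supp q\subset\overline B_b$.\qed

\section{Proof of Theorem \ref{thm:solve}}\label{sec:solve}

We first treat $q_1=q_2=0$, for which it is enough to consider real functions. Until the last subsection, constants depend only on $d$, and $K\ge K_1(d)$ is large. Put $z=y-x$. We write $\nabla$ and $\Delta$ for derivatives in $x$ at fixed $z$, and $\partial$ for the gradient in $z$. The derivative at fixed $y$ is $\nabla_x=\nabla-\partial$.

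Let $\cH_n$ be the space of homogeneous harmonic polynomials of degree $n$ in $z$, with the norm $|\cdot|$ of $L^2(\mathbb S^{d-1})$. Let $Z_j:\cH_n\to\cH_{n+1}$ be the adjoint of $\partial_j$. Set
\[
n'=n+\tfrac d2,\qquad\lambda_n^2=n'(n'+K),\qquad\gamma_n=\int_0^1\sigma^{2n+d-1}(1-\sigma^2)^K\dd\sigma=\tfrac12\mathrm B(n',K+1).
\]
In particular $\gamma_{n+1}/\gamma_n=n'/(n'+K+1)$. We shall use the standard commutator identity, valid for $b\in C_c^\infty$ and smooth real $\Psi$:
\begin{equation}\label{eq:comm}
\|e^{\Psi}\Delta e^{-\Psi}b\|^2-\|e^{-\Psi}\Delta e^{\Psi}b\|^2
=\int8\Psi''(\nabla b,\nabla b)+\big(8\Psi''(\nabla\Psi,\nabla\Psi)-2\Delta^2\Psi\big)b^2 .
\end{equation}

\subsection{Estimates in one fiber}
Let $|\cdot|_K$ be the norm of $L^2(B_1,(1-|\xi|^2)^K\dd\xi)$. Let $\lambda$ be the operator that multiplies the component of angular degree $n$ by $\lambda_n$. Define $m>0$ by $m^2=K(1+K|\xi|^2)(1-|\xi|^2)^{-2}$.

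\begin{lemma}\label{lem:fiber}
\begin{enumerate}[i)]
\item There is a linear map $\cG$ such that $\Delta\cG F=F$ in $B_1$, $\cG F$ is orthogonal to the harmonic functions, and $|\lambda\cG F|_K\le CK^{-1/2}|F|_K$.
\item If $p\in\cH_n$, then $|mp|_K+|\partial p|_K\le C\lambda_n|p|_K$ and $|m^2p|_K\le C\lambda_n^2|p|_K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\sigma=|\xi|$, $\delta=1-\sigma^2$ and $\Psi=-\frac K2\log\delta$. Then $\Psi''\ge KI$, $\Psi''(\nabla\Psi,\nabla\Psi)\ge K^3\sigma^2\delta^{-4}$ and $|\Delta^2\Psi|\le CK(1+\sigma^2\delta^{-4})$. Recall that $\int|\nabla b|^2+K^2\sigma^2b^2\ge dK\int b^2$. For large $K$, \eqref{eq:comm} therefore gives
\[
\|e^\Psi\Delta e^{-\Psi}b\|^2\ge K\int|\nabla b|^2+K^2\sigma^2b^2,\qquad b\in C_c^\infty(B_1).
\]
If $b$ has angular degree $n$, the integral is also at least $\int(n^2\sigma^{-2}+K^2\sigma^2)b^2$. Combining the two lower bounds, it is at least $c\lambda_n^2\int b^2$. Part i) follows by duality in each degree, taking the solution of minimal norm.

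For ii), \eqref{eq:A1} gives $|\partial p|_K^2=2n(n'+K)|p|_K^2$. Next, $m^4\le2(K^2+K^4\sigma^4)\delta^{-4}$, and
\[
\frac{K^2\mathrm B(n',K-3)+K^4\mathrm B(n'+2,K-3)}{\mathrm B(n',K+1)}\le C\frac{(n'+K)^4}{K^2}+Cn'^2(n'+K)^2\le C\lambda_n^4 .
\]
Finally, $|mp|_K^2\le|m^2p|_K|p|_K$.
\end{proof}

\subsection{A Carleman estimate for the Taylor coefficients}
Consider finite sequences $a=(a_n)_{n\ge0}$ with $a_n\in C_c^\infty(Y,\cH_n)$, and set $a_{-1}=0$. Define
\[
(Ta)_n=\Delta a_n+2Z\cdot\nabla a_{n-1},\qquad\|a\|_*^2=\sum_n\int\gamma_n^{-1}r^{-2n}|a_n|^2\,\dd x .
\]

\begin{proposition}\label{prop:key}
If $\eps_0$ is small enough, depending only on $d$, then
\[
\sum_n\int\gamma_n^{-1}r^{-2n}\big(r^{-2}\lambda_n^2|a_n|^2+|\nabla a_n|^2\big)\,\dd x\le C\|Ta\|_*^2 .
\]
\end{proposition}
\begin{proof}
Replace $\gamma_0$ by $\gamma_0/2$, which changes both sides by at most a factor $2$. Put $e^{2\Phi_n}=\gamma_n^{-1}r^{-2n}$, and let $\langle\cdot,\cdot\rangle_n$ be the inner product with this weight. For it, the adjoint of $\nabla$ is $-D_n$, where $D_n=\nabla+2n\nabla\psi$. We write $D_n^2=D_n\cdot D_n$. The formula for $\gamma_{n+1}/\gamma_n$ gives
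\begin{equation}\label{eq:ratios}
e^{2\Phi_n}\le2r^2\frac{n'}{n'+K}e^{2\Phi_{n+1}},\qquad
\rho_n:=\frac{\gamma_{n-1}\gamma_{n+1}}{\gamma_n^2}\le\frac{n'}{n'-1}\quad(n\ge1).
\end{equation}
For $n=1$ the bound on $\rho_n$ holds with an extra factor $\frac12$. With the forms $\mathcal Q$ and $G_n$ of Appendix \ref{app}, set
\[
U_n=D_{n+1}a_n,\qquad I_n=e^{2\Phi_{n+1}}\big(|\nabla a_n|^2+n'^2\mu^2|a_n|^2\big),
\]
\[
\mathcal M=\sum_n\int e^{2\Phi_{n+1}}\big(G_n(U_n)+n'^3\mu|a_n|^2\big),\qquad\mathcal E=\sum_n\int r\mu\,n'I_n .
\]
We estimate the three terms in
\[
\|Ta\|_*^2=\sum_n\Big(4\|Z\cdot\nabla a_n\|^2_{n+1}+\|\Delta a_n\|_n^2+4\langle\Delta a_{n+1},Z\cdot\nabla a_n\rangle_{n+1}\Big).
\]

\emph{First term.} Integrate by parts twice, using $[\nabla_j,(D_{n+1})_k]=2(n+1)\psi_{jk}$. This gives
\[
\|Z\cdot\nabla a_n\|^2_{n+1}=\int e^{2\Phi_{n+1}}\Big(\mathcal Q(U_n)+2(n+1)\sum_{j,k}\psi_{jk}\langle Z_ja_n,Z_ka_n\rangle\Big).
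\]
By \eqref{eq:adm} and \eqref{eq:A1}, the second summand is at least $cn'^3\mu|a_n|^2$.

\emph{Second term.} Apply \eqref{eq:comm} with the convex function $\Psi=\Phi_n$ and $b=e^{\Phi_n}a_n$. Since $|\Delta^2\Phi_n|\le Cn\mu^4$ and $r\mu\le1$, \eqref{eq:ratios} gives
\[
\|\Delta a_n\|_n^2\ge\|D_n^2a_n\|_n^2-C\int r\mu\,n'I_n .
\]

\emph{Third term.} Let $v_j=\partial_ja_{n+1}$ and $D=D_{n+1}$. Then $\dv U_{n+1}=\sum_j(D_j+2\psi_j)v_j$, and
\[
\langle\Delta a_{n+1},Z\cdot\nabla a_n\rangle_{n+1}+\langle\dv U_{n+1},D_n^2a_n\rangle_{n+1}=\sum_j\langle v_j,R_ja_n\rangle_{n+1},
\]
where
\begin{align*}
R_j&=D^2\nabla_j-(\nabla_j-2\psi_j)D_n^2\\
&=-(n+1)(4\nabla\psi_j\cdot D+2\Delta\psi_j)+\nabla_j\big(4\nabla\psi\cdot D+2\Delta\psi-4|\nabla\psi|^2\big)+2\psi_jD_n^2 .
\end{align*}
Integrate by parts once in the last two summands. By \eqref{eq:adm},
\[
\Big|\sum_j\langle v_j,R_ja_n\rangle_{n+1}\Big|\le C\int e^{2\Phi_{n+1}}\mu\,(|\nabla v|+n'\mu|v|)(|\nabla a_n|+n'\mu|a_n|)\le C\int r\mu\,n'\sqrt{I_nI_{n+1}} .
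\]
The last step uses $|\partial p|\le Cn'|p|$ on $\cH_{n+1}$ and $e^{\Phi_{n+1}}\le Cre^{\Phi_{n+2}}$. Moreover, since $e^{4\Phi_{n+1}-2\Phi_n}=\rho_{n+1}e^{2\Phi_{n+2}}$,
\[
4|\langle\dv U_{n+1},D_n^2a_n\rangle_{n+1}|\le\|D_n^2a_n\|_n^2+4\rho_{n+1}\|\dv U_{n+1}\|_{n+2}^2 .
\]

We now add the three estimates, and the terms $\|D_n^2a_n\|_n^2$ cancel. Lemma \ref{lem:forms} and the bounds on $\rho_n$ give $\mathcal Q(U)-\rho_n|\dv U|^2\ge G_n(U)$, where the divergence is absent for $n=0$. Hence
\begin{equation}\label{eq:ME}
\|Ta\|_*^2\ge c\mathcal M-C\mathcal E .
\end{equation}

It remains to absorb $\mathcal E$. Let $b=(r\mu)^{1/2}e^{\Phi_{n+1}}a_n$. Then $(r\mu)^{1/2}e^{\Phi_{n+1}}U_n=\nabla b+\beta b$, where the vector field $\beta$ satisfies $|\beta|\le Cn'\mu$. By Lemma \ref{lem:forms} ii) and Plancherel's theorem,
\[
cn'\int|\nabla b|^2\le\int G_n(\nabla b)\le2\int G_n(\nabla b+\beta b)+Cn'^3\int\mu^2|b|^2 .
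\]
Therefore
\[
\int r\mu\,n'I_n\le C\int e^{2\Phi_{n+1}}\big(r\mu\,G_n(U_n)+r\mu^3n'^3|a_n|^2\big).
\]
Since $r\mu\le r\mu^2\le\eps_0$, we get $\mathcal E\le C\eps_0\mathcal M$. For small $\eps_0$, \eqref{eq:ME} gives $\mathcal M+\mathcal E\le C\|Ta\|_*^2$. By \eqref{eq:ratios}, $\mathcal M$ controls the terms $r^{-2}\lambda_n^2|a_n|^2$ in the statement, and $\mathcal E$ controls the terms $|\nabla a_n|^2$.
\end{proof}

\subsection{The free system}
From now on $\cG$ denotes the operator of Lemma \ref{lem:fiber}, applied in the variable $\xi=z/r(x)$ for each $x$. Thus $\Delta_y(r^2\cG F)=F$ in $\cU$.

\begin{proposition}\label{prop:free}
If $\|rF\|_K<\infty$ and $\Delta_yF_1=\Delta_xF_2$ in $\cU$, then there is $u$ with $\Delta_xu=F_1$, $\Delta_yu=F_2$ and $\|u\|_K\le CK^{-1/2}\|rF\|_K$.
\end{proposition}
\begin{proof}
Let $v=r^2\cG F_2$. We look for $u=v+h$, where $h=\sum h_n$ and $h_n(x)\in\cH_n$. For such functions, $\|h\|_K^2=\sum\int\gamma_nr^{2n}|h_n|^2$. Given a sequence $a$ as above, put
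\[
p_n=\gamma_n^{-1}r^{-2n}a_n,\qquad p=\sum p_n,\qquad W=r^{-d}(1-|\xi|^2)_+^K,\qquad\varphi_a=Wp .
\]
Then $\iint h\varphi_a=\sum\int\langle h_n,a_n\rangle$. Since $\Delta_xh=\Delta h-2\partial\cdot\nabla h$, we have
\begin{equation}\label{eq:dual}
\iint h\,\Delta_x\varphi_a=\sum_n\int\langle h_n,(Ta)_n\rangle .
\end{equation}
This holds first for smooth finite sums $h$, and then by density. We claim that the functional $L(a)=\iint F_1\varphi_a-\iint v\,\Delta_x\varphi_a$ satisfies
\begin{equation}\label{eq:L}
|L(a)|\le CK^{-1/2}\|rF\|_K\|Ta\|_* .
\end{equation}

The first integral is at most $\|rF_1\|_K\|r^{-1}a\|_*$. It obeys \eqref{eq:L} by Proposition \ref{prop:key}, because $\lambda_n^2\ge K$. For the second, write
\[
\Delta_x\varphi_a=W\Big(\Delta_xp+\sum_nS_n\Big),\qquad S_n=W^{-1}(2\nabla_xW\cdot\nabla_xp_n+p_n\Delta_xW).
\]
The function $\Delta_xp$ is harmonic in $y$, so it is orthogonal to $v$ in each fiber. We have $\nabla_x|\xi|^2=-2\xi/r+2|\xi|^2\nabla\psi$. Together with \eqref{eq:adm}, this shows that
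\[
|\nabla_xW|\le Cr^{-1}mW,\qquad|\Delta_xW|\le Cr^{-2}m^2W,
\]
and that $S_n$ contains only angular degrees between $n-2$ and $n+2$. By Lemma \ref{lem:fiber} ii), in each fiber,
\[
|S_n|_K\le Cr^{-1}\lambda_n\big(|\nabla p_n|_K+r^{-1}\lambda_n|p_n|_K\big).
\]
Also $|\lambda v|_K\le CK^{-1/2}r^2|F_2|_K$. The Cauchy-Schwarz inequality now gives
\[
\Big|\iint v\,\Delta_x\varphi_a\Big|\le CK^{-1/2}\|rF_2\|_K\Big(\sum_n\|\nabla p_n\|_K^2+\lambda_n^2\|r^{-1}p_n\|_K^2\Big)^{1/2}.
\]
Here $|p_n|_K^2=\gamma_n^{-1}r^{-2n}|a_n|^2$ and $|\nabla p_n|_K^2\le C\gamma_n^{-1}r^{-2n}(|\nabla a_n|^2+n^2\mu^2|a_n|^2)$. Since $n\mu\le\lambda_n/r$, Proposition \ref{prop:key} proves \eqref{eq:L}.

By the Hahn-Banach theorem and \eqref{eq:dual}, there is $h$ with $\|h\|_K\le CK^{-1/2}\|rF\|_K$ such that $u=v+h$ satisfies
\begin{equation}\label{eq:weak}
\iint u\,\Delta_x\varphi_a=\iint F_1\varphi_a\qquad\text{for all }a .
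\end{equation}
This $u$ obeys the required bound, and $\Delta_yu=F_2$.

It remains to show that $\Theta=\Delta_xu-F_1$ vanishes. The compatibility condition gives $\Delta_y\Theta=0$. So $\Theta$ is harmonic in $z$, with Taylor coefficients $\Theta_n$ that are distributions in $x$. Let $a$ have a single component $a_n$, and let $\vartheta_k(|\xi|)$ be standard cutoffs that remove a layer of width $1/k$ at $|\xi|=1$. Testing $\Theta$ against $\vartheta_k\varphi_a$ gives $c_k\langle\Theta_n,a_n\rangle$, with constants $c_k\to1$. On the other hand, $|\Delta_x(\vartheta_k\varphi_a)|\le C_{a,K,M}(1-|\xi|^2)^{K-2}$ uniformly in $k$. By dominated convergence and \eqref{eq:weak}, the same pairing tends to $0$. Hence every $\Theta_n$ vanishes, and $\Theta=0$.
\end{proof}

\subsection{Adding the potentials}
Let $P_2F_1=P_1F_2$. Then $\Delta_xF_2-\Delta_yF_1=g$, where $g=q_1F_2-q_2F_1$. Put $F_1'=-r^2\cG g$, so that $\Delta_y(F_1-F_1')=\Delta_xF_2$. Proposition \ref{prop:free} gives $u$ with $-\Delta_xu=F_1-F_1'$ and $-\Delta_yu=F_2$. The remainder is
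\[
\widetilde F:=F-(P_1u,P_2u)=(F_1'-q_1u,\,-q_2u).
\]
It satisfies the same compatibility condition as $F$, because $P_1$ and $P_2$ act in different variables. Since $r\le1$, Lemma \ref{lem:fiber} and Proposition \ref{prop:free} give
\[
\|u\|_K+\|r\widetilde F\|_K\le C_qK^{-1/2}\|rF\|_K ,
\]
where $C_q$ depends only on $d$ and $\|q_j\|_{L^\infty}$. For $K\ge4C_q^2$ we iterate this construction and sum the resulting geometric series. This proves Theorem \ref{thm:solve}.\qed

\appendix
\section{Identities for spherical harmonics}\label{app}

For $n\ge1$ let $N=2n+d-2=2(n'-1)$. If $p\in\cH_n$, then $z_jp-N^{-1}|z|^2\partial_jp\in\cH_{n+1}$. By orthogonality of different degrees,
\begin{equation}\label{eq:A0}
\langle z_jp,p'\rangle=N^{-1}\langle\partial_jp,p'\rangle\quad(p'\in\cH_{n-1}),\qquad Z_jp=(N+2)\big(z_jp-N^{-1}|z|^2\partial_jp\big).
\end{equation}
For $n=0$ we have $Z_jp=d\,z_jp$. Euler's identity gives the first formula below. The second follows from it, since $\sum_j|Z_jp|^2=(N+2)^2(1-n/N)|p|^2$ for $n\ge1$:
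\begin{equation}\label{eq:A1}
\sum_j|\partial_jp|^2=n(2n+d-2)|p|^2,\qquad\sum_j|Z_jp|^2\ge2n'^2|p|^2 .
\end{equation}
For $U=(U_1,\dots,U_d)\in\cH_n^d$, define
\[
\mathcal Q(U)=\sum_{j,k}\langle Z_jU_k,Z_kU_j\rangle,\qquad\dv U=\sum_j\partial_jU_j,\qquad|\curl U|^2=\sum_{j,k}|\partial_jU_k-\partial_kU_j|^2 ,
\]
and
\[
G_0(U)=|U|^2,\qquad G_1(U)=\tfrac12|\dv U|^2+\tfrac1d|\curl U|^2,\qquad G_n(U)=\tfrac1N|\curl U|^2\quad(n\ge2).
\]

\begin{lemma}\label{lem:forms}
\begin{enumerate}[i)]
\item For $n=0$, $\mathcal Q(U)=d|U|^2$. For $n\ge1$,
\[
\mathcal Q(U)=\frac{n'}{n'-1}\Big(|\dv U|^2+\frac1N|\curl U|^2+(d-2)|U|^2\Big).
\]
\item $G_n(U)\le Cn'|U|^2$. Moreover, $G_n(\xi_1p,\dots,\xi_dp)\ge cn'|\xi|^2|p|^2$ for all $\xi\in\R^d$ and all $p\in\cH_n$, real or complex.
\end{enumerate}
\end{lemma}
\begin{proof}
The case $n=0$ is immediate, so let $n\ge1$. By \eqref{eq:A0},
\[
\partial_kZ_jU_k=(N+2)\Big(\delta_{jk}U_k+z_j\partial_kU_k-N^{-1}\big(2z_k\partial_jU_k+|z|^2\partial_j\partial_kU_k\big)\Big).
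\]
Pair this with $U_j$ and sum over $j,k$. The last term has degree $n-2$ on the sphere and drops out. Using \eqref{eq:A0} again,
\[
\mathcal Q(U)=(N+2)\Big(|U|^2+\frac1N|\dv U|^2-\frac2{N^2}\sum_{j,k}\langle\partial_jU_k,\partial_kU_j\rangle\Big).
\]
By \eqref{eq:A1}, $2\sum\langle\partial_jU_k,\partial_kU_j\rangle=2nN|U|^2-|\curl U|^2$. This proves i).

The upper bound in ii) follows from \eqref{eq:A1}. For the lower bound we may assume, after a rotation, that $\xi$ is the first coordinate vector. Then $\dv U=\partial_1p$ and $|\curl U|^2=2\sum_{j>1}|\partial_jp|^2$, which settles $n=1$. For $n\ge2$, the equation $\partial_1^2p=-\sum_{j>1}\partial_j^2p$ gives
\[
|\partial\,\partial_1p|^2\le(d-1)\sum_{j>1}|\partial\,\partial_jp|^2 .
\]
Applying \eqref{eq:A1} in degree $n-1$, we get $|\partial_1p|^2\le(d-1)\sum_{j>1}|\partial_jp|^2$. Hence $|\curl U|^2\ge2nN|p|^2/d$.
\end{proof}

\begin{thebibliography}{DMMN24}
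\small
\bibitem[BIY15]{BIY15} E. Bl{\aa}sten, O. Imanuvilov, M. Yamamoto, Stability and uniqueness for a two-dimensional inverse boundary value problem for less regular potentials, \emph{Inverse Probl. Imaging} 9 (2015).
\bibitem[BLU26]{BLU26} L. Busch, T. Liimatainen, G. Uhlmann, Density of products of solutions and the linearized Calder\'on problem in an analytic background, arXiv:2610.19288.
\bibitem[Buk08]{Buk08} A. L. Bukhgeim, Recovering a potential from Cauchy data in the two-dimensional case, \emph{J. Inverse Ill-Posed Probl.} 16 (2008).
\bibitem[CMMS26]{CMMS26} C. Castro, F. Maci\`a, C. Mero\~no, D. S\'anchez-Mendoza, Characterization of Dirichlet-to-Neumann maps via the Born approximation, arXiv:2601.11975.
\bibitem[DKSU09]{DKSU09} D. Dos Santos Ferreira, C. Kenig, J. Sj\"ostrand, G. Uhlmann, On the linearized local Calder\'on problem, \emph{Math. Res. Lett.} 16 (2009).
\bibitem[DMMN24]{DMMN24} T. Daud\'e, F. Maci\`a, C. Mero\~no, F. Nicoleau, Stable factorization of the Calder\'on problem via the Born approximation, arXiv:2402.06321.
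\bibitem[DN16]{DN16} T. Daud\'e, F. Nicoleau, Local inverse scattering at a fixed energy for radial Schr\"odinger operators and localization of the Regge poles, \emph{Ann. Henri Poincar\'e} 17 (2016).
\bibitem[DS11]{DS11} N. Dairbekov, V. Sharafutdinov, On conformal Killing symmetric tensor fields on Riemannian manifolds, \emph{Siberian Adv. Math.} 21 (2011).
\bibitem[Fei26]{Fei26} A. Feizmohammadi, The planar Calder\'on problem for $L^p$ potentials, arXiv:2609.28047.
\bibitem[GK80]{GK80} V. Guillemin, D. Kazhdan, Some inverse spectral results for negatively curved $n$-manifolds, \emph{Proc. Sympos. Pure Math.} 36 (1980).
\bibitem[H\"or63]{Hor63} L. H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963.
\bibitem[H\"or65]{Hor65} L. H\"ormander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, \emph{Acta Math.} 113 (1965).
\bibitem[HPS19]{HPS19} B. Harrach, V. Pohjola, M. Salo, Monotonicity and local uniqueness for the Helmholtz equation, \emph{Anal. PDE} 12 (2019).
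\bibitem[HS10]{HS10} B. Harrach, J. K. Seo, Exact shape-reconstruction by one-step linearization in electrical impedance tomography, \emph{SIAM J. Math. Anal.} 42 (2010).
\bibitem[HU13]{HU13} B. Harrach, M. Ullrich, Monotonicity-based shape reconstruction in electrical impedance tomography, \emph{SIAM J. Math. Anal.} 45 (2013).
\bibitem[Ike00]{Ike00} M. Ikehata, Reconstruction of the support function for inclusion from boundary measurements, \emph{J. Inverse Ill-Posed Probl.} 8 (2000).
\bibitem[KG08]{KG08} A. Kirsch, N. Grinberg, \emph{The Factorization Method for Inverse Problems}, Oxford University Press, 2008.
\bibitem[KS03]{KS03} S. Kusiak, J. Sylvester, The scattering support, \emph{Comm. Pure Appl. Math.} 56 (2003).
\bibitem[MMS25]{MMS25} F. Maci\`a, C. Mero\~no, D. S\'anchez-Mendoza, The Born approximation for the fixed energy Calder\'on problem, arXiv:2501.05889.
\bibitem[Nac88]{Nac88} A. Nachman, Reconstructions from boundary measurements, \emph{Ann. of Math.} 128 (1988).
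\bibitem[Nov88]{Nov88} R. G. Novikov, Multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$, \emph{Funct. Anal. Appl.} 22 (1988).
\bibitem[OAI26]{OAI26} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, github.com/openai/math, 2026.
\bibitem[PS23]{PS23} G. Paternain, M. Salo, Carleman estimates for geodesic X-ray transforms, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 56 (2023).
\bibitem[Sim99]{Sim99} B. Simon, A new approach to inverse spectral theory, I. Fundamental formalism, \emph{Ann. of Math.} 150 (1999).
\bibitem[SU87]{SU87} J. Sylvester, G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem, \emph{Ann. of Math.} 125 (1987).
\end{thebibliography}

\end{document}
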